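\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\textbf{#1.} }{\ \hfill\rule{0.5em}{0.5em}\medskip}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}
\title{Weak pinning generates a mass without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study real-valued gradient interfaces on $\ZZ^d$, $d\ge2$, attracted to height zero by a $\delta$-potential or a square well, which may be diluted. We prove that an arbitrarily weak attraction localizes the interface and makes its covariances decay exponentially, for interactions that are even, nondecreasing in the modulus of the gradient, and satisfy a moment condition. Neither convexity nor smoothness is needed. The result covers the continuous SOS model, uniform Lipschitz surfaces and the nonconvex models of Biskup and Koteck\'y.
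\end{abstract}

\bigskip

Much of the theory of effective interface models rests on the hypothesis that the interaction $V$ between neighbouring heights satisfies
\begin{equation}\label{convex}
0<c_-\le V''\le c_+<\infty .
\end{equation}
The reason is technical: \eqref{convex} gives access to the Brascamp--Lieb inequality and to the Helffer--Sj\"ostrand random walk representation. The price is high. One has to leave out the continuous SOS model, $V(s)=|s|$, and the hammock potential of \cite{BLL}, which vanishes on $[-1,1]$ and is infinite elsewhere. Nor can one take for granted that the conclusions survive without \eqref{convex}, since nonconvex interactions can produce phase coexistence \cite{BK}. It is therefore important to find out which phenomena are robust. For the fluctuations of a free interface this has been the object of much work, see, e.g., \cite{MiPe,MaPe,Se}. Here we take up the question for pinning.

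A free interface is massless: one expects its correlations to decay slowly and, in dimension two, its variance to diverge with the size of the system. The slightest reward for staying near height $0$ should change both features. To be precise, let $d\ge2$, $\Lambda\Subset\ZZ^d$, $\eta>0$, $a\ge0$ and $\omega\in\{0,1\}^{\ZZ^d}$. Let $\lambda_a$ be the uniform probability measure on $[-a,a]$, with $\lambda_0=\delta_0$. We set $X_i=0$ for $i\notin\Lambda$ and consider
\begin{equation}\label{model}
\PP^\omega_\Lambda(dX)\ \propto\ \exp\Bigl(-\sum_{\{i,j\}:\,i\sim j}V(X_i-X_j)\Bigr)\prod_{i\in\Lambda}\bigl(dX_i+\eta\,\omega_i\,\lambda_a(dX_i)\bigr).
\end{equation}
This is $\delta$-pinning if $a=0$, and pinning by a square well if $a>0$. We call a site \emph{active} if $\omega_i=1$; the usual homogeneous model is $\omega\equiv1$. For even $V$ the field is centred. The question is whether, for \emph{every} $\eta>0$, the covariance $\EE^\omega_\Lambda[X_xX_y]$ is at most $Ce^{-m|x-y|}$ for some $m>0$, uniformly in $\Lambda$. One then says that the pinning generates a mass.

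For the two-dimensional Gaussian model, localization was proved by Dunlop, Magnen, Rivasseau and Roche \cite{DMRR}, and exponential decay by Bolthausen and Brydges \cite{BB}. Under \eqref{convex}, localization is due to Deuschel and Velenik \cite{DV} and exponential decay to Ioffe and Velenik \cite{IV}. Bolthausen and Velenik \cite{BV} found the order of the Gaussian mass as $\eta\downarrow0$. We refer to \cite{Ve} for a review, and for the role that convexity plays in these results. To our knowledge, mass generation at weak pinning has remained open without \eqref{convex}, even for $\omega\equiv1$ and for the two convex examples above. Diluted potentials were studied by Janvresse, de la Rue and Velenik \cite{JRV}. They showed, under \eqref{convex}, that a positive density of active sites yields a positive density of pinned sites, however the active sites are arranged. They did not consider correlations.

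We replace convexity by monotonicity. Our assumption on $V:\RR\to[0,\infty]$ is
\begin{equation}\label{hypV}
\begin{gathered}
V\text{ is even and nondecreasing on }[0,\infty),\qquad V(0)=V(0+)=0,\\
\int|s|^p\,e^{-V(s)}\,ds<\infty\quad\text{for some }p>2 .
\end{gathered}
\end{equation}
This allows $|s|^\alpha$ for every $\alpha>0$, the hammock potential, the potentials of \cite{BK}, potentials with jumps or flat pieces, and even $\beta\log(1+s^2)$ with $\beta>3/2$.

The environment $\omega$ may be deterministic or random, and $\bE$ denotes the average over it. Say that a random subset of $\ZZ^d$ is \emph{$\eps$-rare} if it contains any given finite set $S$ with probability at most $\eps^{|S|}$. The \emph{cells} of side $K$ are the cubes $Kz+\{0,\dots,K-1\}^d$, indexed by $z\in\ZZ^d$. Given $\delta>0$, a cell is \emph{rich} if it has at least $\delta K^d$ active sites, and \emph{poor} otherwise. We assume that, for some $\delta>0$,
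\begin{equation}\label{hypO}
\text{for every $\eps>0$, the poor cells are $\eps$-rare for infinitely many $K$.}
\end{equation}
Throughout, $|\cdot|$ is the supremum norm on $\ZZ^d$ and $\dist$ is the graph distance.

\begin{theorem}\label{thm}
Let $d\ge2$, $a\ge0$ and $\eta_0>0$, and assume \eqref{hypV} and \eqref{hypO}. There exist $C<\infty$ and $m>0$ such that, for all $\eta\ge\eta_0$ and all $x,y\in\ZZ^d$,
\begin{gather}
\bE\Bigl[\sup_\Lambda\,\EE^\omega_\Lambda\bigl[|X_x|^p\bigr]\Bigr]\le C,\label{loc}\\
\bE\Bigl[\sup_\Lambda\,\bigl|\EE^\omega_\Lambda[X_xX_y]\bigr|\Bigr]\le Ce^{-m|x-y|}.\label{mass}
\end{gather}
\end{theorem}

\begin{corollary}\label{cor}
Let $d\ge2$, $a\ge 0$ and $\eta>0$, and assume \eqref{hypV}.
\begin{enumerate}
\item If $\omega\equiv1$, or more generally if every cube of some fixed side $K_0$ contains an active site, then there are $C,m>0$ such that
\[
0\le\EE^\omega_\Lambda[X_xX_y]\le Ce^{-m|x-y|}\qquad\text{for all }\Lambda,x,y .
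\]
The same holds for the unpinned interface conditioned to stay between two walls at heights $\pm a$, for any $a>0$.
\item If the $\omega_i$ are i.i.d.\ with positive mean, there is $m>0$ such that the following holds for almost every $\omega$. The family $(\PP^\omega_\Lambda)_\Lambda$ is tight, and each limit point is centred and satisfies $\limsup_{|y|\to\infty}|y|^{-1}\log\EE[X_xX_y]\le-m$ for all $x$.
\end{enumerate}
\end{corollary}

We do not try to find the order of $m$ as $\eta\downarrow0$. We also claim nothing about nonmonotone interactions, whose wells may favour alternating signs.

The proof has two parts. The first uses the idea of \cite{JRV}, which builds on \cite{DV}. One expands over the pinned set, pins one site in each rich cell, and bounds the cost by Jensen's inequality, regardless of where the rich cells are. In \cite{JRV} the entropy $K^2$ of a cell is set against a cost $\sqrt{\log K}$, which comes from \eqref{convex}. But a cost of order $K$ would do, and we show that monotonicity alone provides it. The second part replaces the random walk representation. We construct a conserved current, which is absorbed where the interface is pinned, and show that it loses a fixed fraction of its flux in each layer that it crosses.

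Several other ingredients are borrowed. The use of mixtures of hammock potentials and of reflection clusters for monotone interactions follows Cohen-Alloro and Peled \cite{CP}. A cluster representation also serves to prove exponential decay, by a different argument, in the recent work \cite{MP} on entropic repulsion. Our conservation law is a Ward identity in the spirit of \cite{AS}, and the final iteration is Widman's hole-filling argument \cite{Wi}.

We shall use two classical results. For a convex body $\cK\subset\RR^n$ with its uniform measure, the \emph{density} of a nonzero linear form always means the version proportional to the volumes of the sections of $\cK$.
\begin{itemize}
\item \emph{Brunn's theorem} (see \cite{Ga}) implies that, if $\cK=-\cK$, this density is even and nonincreasing on $[0,\infty)$.
\item \emph{The Holley--Preston and FKG inequalities} \cite{Pr,KR}. Let $f_1,f_2$ be probability densities on $\RR^n$ with $f_1(X\vee Y)f_2(X\wedge Y)\ge f_1(X)f_2(Y)$ for all $X,Y$. Then $f_1$ stochastically dominates $f_2$. If this condition holds with $f_1=f_2$, increasing events are positively correlated under $f_1$.
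\end{itemize}

\medskip
\begin{proof}[Proof of Theorem~\ref{thm}]
The constants $c,C$ may change from line to line. They never depend on $\Lambda$, $x$, $y$, on $\eta\ge\eta_0$, or on the realization of $\omega$.

\smallskip
\textsc{Step 1.} We reduce \eqref{mass} to a percolation estimate. By \eqref{hypV}, there is a probability measure $\nu$ on $(0,\infty)$, with $\int t^{p+1}\nu(dt)<\infty$, such that
\[
e^{-V(s)}=\int\ind_{(|s|\le t)}\,\nu(dt)
\]
for $s=0$ and for all but countably many other $s$. The exceptional values do not affect \eqref{model}. Insert this formula for every edge, and expand the product over $\Lambda$. This couples $X$ with a set $A$ of active sites of $\Lambda$ and a family of \emph{lengths} $\ell=(\ell_e)$, indexed by the edges of $\ZZ^d$. The law of $(A,\ell)$ is
\[
\QQ^\omega_\Lambda(A,d\ell)\ \propto\ \eta^{|A|}\,Z(A,\ell)\prod_e\nu(d\ell_e),
\]
where
\[
Z(A,\ell)=\int\prod_{i\sim j}\ind_{(|X_i-X_j|\le\ell_{ij})}\prod_{i\in A}\lambda_a(dX_i)\prod_{i\in\Lambda\setminus A}dX_i .
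\]

The length of a lattice path is the sum of the lengths of its edges, and $d_\ell$ is the associated distance. Put
\[
\bar A=A\cup\Lambda^c,\qquad D(i)=\min\{d_\ell(i,\Lambda^c),\ a+d_\ell(i,A)\},\qquad U=\{i:D(i)>0\}.
\]
Thus $U=\Lambda\setminus A$ if $a=0$, and $U=\Lambda$ if $a>0$. The function $D$ is $1$-Lipschitz for $d_\ell$. Given $(A,\ell)$, the field vanishes off $U$, and its law is the uniform measure $\mu$ on the polytope
\[
\cK=\bigl\{X\in\RR^U:\ |X_i|\le D(i)\text{ for }i\in U,\ \ |X_i-X_j|\le\ell_{ij}\text{ for }i\sim j\text{ in }U\bigr\}.
\]
We extend the elements of $\cK$ by $0$. They are then exactly the $1$-Lipschitz functions for $d_\ell$ that lie between $-D$ and $D$. The polytope $\cK$ has nonempty interior, is symmetric, is stable under $\vee$ and $\wedge$, and contains $D$.

Call an edge $ij$ \emph{open} if $|X_i|+|X_j|>\ell_{ij}$, and write $x\lra y$ if $x$ and $y$ are in the same open cluster. On an open edge $X_iX_j>0$. On a closed edge, all choices of signs are allowed. Hence, given $A$, $\ell$ and $(|X_i|)_i$, the clusters in $U$ carry independent symmetric signs. In particular,
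\begin{equation}\label{covrep}
\EE^\omega_\Lambda[X_xX_y]=\EE^\omega_\Lambda\bigl[|X_xX_y|\,\ind_{(x\lra y)}\bigr]\ge0 .
\end{equation}
By H\"older's inequality, with exponents $p$, $p$ and $p/(p-2)$, the theorem will follow from \eqref{loc} and
\begin{equation}\label{conn}
\bE\Bigl[\sup_\Lambda\PP^\omega_\Lambda(x\lra y)\Bigr]\le Ce^{-c|x-y|}.
\end{equation}

\smallskip
\textsc{Step 2.} We study the law of $(A,\ell)$. For an event $\cE$ depending on $(\bar A,\ell)$, set
\[
\QQ^*(\cE)=\bE\Bigl[\sup_\Lambda\QQ^\omega_\Lambda(\cE)\Bigr].
\]
This set function is monotone and countably subadditive, so union bounds apply to it. For sets determined by $(\bar A,\ell)$, the word ``rare'' will refer to $\QQ^*$.

\smallskip
\textsc{Step 2.1.} We start with the effect of changing one length or pinning one site. Fix $A$ and all lengths but $\ell_{ij}$, and write $z(t)$ for $Z(A,\ell)$ at $\ell_{ij}=t$. For $t<t'$, the ratio $z(t)/z(t')$ is the $\mu$-probability that $|X_i-X_j|\le t$ when $\ell_{ij}=t'$. It lies in $[t/t',1]$ by Brunn's theorem (it equals $1$ if $i,j\notin U$). Therefore
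\[
(1\wedge t)\,z(1)\le z(t)\le(1\vee t)\,z(1).
\]
So the conditional law of any length, given $A$ and all the other lengths, is bounded above by the measure
\begin{equation}\label{nubar}
\bar\nu(dt)=\frac{(1\vee t)\,\nu(dt)}{\int(1\wedge s)\,\nu(ds)} .
\end{equation}
This is a finite measure on $(0,\infty)$ with a finite moment of order $p$. By successive conditioning, the joint law of $k$ distinct lengths given $A$ is bounded by $\bar\nu^{\otimes k}$.

Now let $i\in\Lambda\setminus A$, and let $g$ be the density of $X_i$ under $\mu$. It vanishes outside $[-b,b]$, where $b=a+d_\ell(i,\bar A)$. By Brunn's theorem,
\[
\frac{Z(A\cup\{i\},\ell)}{Z(A,\ell)}=\int g\,d\lambda_a\ge\int g\,d\lambda_b=\frac1{2\bigl(a+d_\ell(i,\bar A)\bigr)} .
\]
By \eqref{nubar}, the mean of $d_\ell(i,\bar A)$ given $A$ is at most $C\dist(i,\bar A)$. We average the last display over $\ell$ given $A$ and use Jensen's inequality. This gives $c_0>0$ such that, for every active $i\in\Lambda\setminus A$,
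\begin{equation}\label{onepin}
\frac{\QQ^\omega_\Lambda(A\cup\{i\})}{\QQ^\omega_\Lambda(A)}\ge\frac{c_0\,\eta_0}{\dist(i,\bar A)} .
\end{equation}

\smallskip
\textsc{Step 2.2.} Call a cell \emph{empty} if it does not meet $\bar A$. We show that, for any $\eps>0$, the empty cells are $\eps$-rare for a suitable $K$.

Let $S$ be a finite set of cells, $r(S)$ of which are rich. Let $\cE_S$ be the event that all cells of $S$ are empty and that each connected component of $S$ is adjacent to a nonempty cell. We claim that, for every $\omega$ and $\Lambda$,
\begin{equation}\label{sparse}
\QQ^\omega_\Lambda(\cE_S)\le e^{|S|}\,q^{r(S)},\qquad q=\frac{2d}{c_0\,\eta_0\,\delta\,K^{d-1}} .
\end{equation}

Take $A$ realizing $\cE_S$, and let $T$ consist of one active site in each rich cell of $S$. Consider a component of $S$ with $n$ cells, $r\ge1$ of them rich, and a site $t_0\in\bar A$ in an adjacent cell. Going around a spanning tree gives a walk on cells that starts at the cell of $t_0$, has at most $2n$ steps, and visits the whole component. Let $t_1,\dots,t_r$ be the sites of $T$ in the component, in the order of the first visits to their cells. Let $\Delta_k\ge1$ be the number of steps between the first visits to the cells of $t_{k-1}$ and $t_k$. Then $\dist(t_{k-1},t_k)\le2dK\Delta_k$ and $\sum_k\Delta_k\le2n$. By Jensen's inequality,
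\[
\prod_{k=1}^r\Delta_k\le(2n/r)^r\le e^n .
\]
We add the sites of $T$ to $A$ in this order, one component after another. By \eqref{onepin},
\[
\QQ^\omega_\Lambda(A\cup T)\ge e^{-|S|}\Bigl(\frac{c_0\,\eta_0}{2dK}\Bigr)^{r(S)}\QQ^\omega_\Lambda(A).
\]
There are at least $(\delta K^d)^{r(S)}$ choices of $T$, and $A\cup T$ determines both $A$ and $T$. Summing over $A$ and $T$ proves \eqref{sparse}.

If the poor cells are $\eps'$-rare, then
\[
\bE\bigl[q^{r(S)}\bigr]\le\bE\Bigl[\prod_{z\in S}\bigl(q+\ind_{(z\text{ is poor})}\bigr)\Bigr]\le(q+\eps')^{|S|}.
\]
Suppose that all cells of a finite set $S_0\neq\emptyset$ are empty. Then $\cE_S$ occurs, where $S$ is the union of the clusters of empty cells that meet $S_0$; this set is finite because $\Lambda$ is. There are at most $4^{dn}$ possibilities for $S$ with $|S|=n$, since $S$ can be explored from $S_0$ by asking, for each of its cells, which of the $2d$ neighbours belong to it. Hence
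\[
\QQ^*(\text{all cells of $S_0$ are empty})\le\sum_{n\ge|S_0|}\bigl(4^de\,(q+\eps')\bigr)^n .
\]
Since $d\ge2$, \eqref{hypO} lets us make $q+\eps'$ as small as we wish. The sum is then at most $\eps^{|S_0|}$, as announced.

This already gives \eqref{loc}. Indeed, $|X_x|\le a+d_\ell(x,\bar A)$, so by \eqref{nubar} the mean of $|X_x|^p$ given $A$ is at most $C(1+\dist(x,\bar A))^p$. If $\dist(x,\bar A)\ge k$, a fixed row of at least $k/K-d$ cells is empty. Thus $\QQ^*(\dist(x,\bar A)\ge k)\le Ce^{-ck}$, and \eqref{loc} follows by summing over $k$.

\smallskip
\textsc{Step 2.3.} We next identify the regions in which local estimates will be available. Let $\eps_0=(4de)^{-2}$. We use two consequences of the union bound.
\begin{itemize}
\item[(i)] The union of two $\eps$-rare sets is $4\sqrt\eps$-rare.
\item[(ii)] Consider an $\eps_0$-rare set and $k$ given vertices of $\ZZ^d$. The event that there are disjoint self-avoiding paths of $n$ vertices starting from them, each with at least $n/2$ vertices in the set, has measure at most $\bigl((2d)^n2^n\eps_0^{n/2}\bigr)^k=e^{-nk}$.
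\end{itemize}

Call a cell \emph{good} if it is nonempty and all edges touching it have length in $[1/M,M]$, and \emph{bad} otherwise. An edge touches at most two cells. So, for large $M$, the cells violating the condition on lengths are $2dK^d\,\bar\nu([1/M,M]^c)^{1/2}$-rare. By Step~2.2 and (i), we can fix $K$, and then $M$, so that the bad cells are $\eps_0$-rare. On a good cell,
\[
D\le D_0:=a+dKM .
\]

Let $N=\lceil2MD_0\rceil+1$. Let $L=nK$ with $n\ge2N$ an integer, and let $\kappa\in(0,1)$, with $2\kappa\le a$ if $a>0$. For $b\in\ZZ^d$ put $B_b^r=\{i:|i-Lb|\le rL\}$. We say that $b$ is \emph{regular} if
\begin{itemize}
\item[(R1)] all edges touching $B_b^4$ have length in $[2\kappa,1/\kappa]$;
\item[(R2)] every lattice path from a site $i\in B^4_b$ to a site $j$ with $|i-j|\ge L$ visits at least $N$ good cells.
\end{itemize}
We claim that $n$ and $\kappa$ can be fixed so that the irregular $b$ are $\eps_0$-rare.

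If (R2) fails, loop erasure gives a self-avoiding path of $n$ cells, at least half of them bad. It starts at one of the at most $(10n)^d$ cells meeting $B_b^4$, and it lies in $B_b^5$. Any finite $S\subset\ZZ^d$ has at least $11^{-d}|S|$ elements in one residue class modulo $11$, and their boxes $B_b^5$ are disjoint. By (ii), for large $n$, the $b$ violating (R2) are $\bigl((10n)^de^{-n}\bigr)^{1/11^d}$-rare. Similarly, for small $\kappa$, the $b$ violating (R1) are $\bigl(2d(9L)^d\,\bar\nu([2\kappa,1/\kappa]^c)\bigr)^{1/11^d}$-rare. We take $n$ large, then $\kappa$ small, and the claim follows from (i).

Let us record what regularity of $b$ implies. A path as in (R2), after its first visit to a good cell, enters $N-1$ other good cells, each through an edge of length at least $1/M$. So it contains
\begin{equation}\label{subpath}
\text{a subpath of length at least $2D_0$, at both ends of which $D\le D_0$.}
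\end{equation}
Its total length is therefore at least $(D(i)-D_0)+2D_0+(D(j)-D_0)$. Hence
\begin{equation}\label{screen}
d_\ell(i,j)\ge D(i)+D(j)\qquad\text{if $i\in B_b^4$ and $|i-j|\ge L$.}
\end{equation}
Finally, $B_b^4$ meets a good cell by (R2), so (R1) gives
\begin{equation}\label{Dbounds}
2\kappa\le D(i)\le D_1:=D_0+8dL/\kappa\qquad\text{for }i\in B_b^4\cap U .
\end{equation}

\smallskip
\textsc{Step 3.} We now fix $\Lambda$, $A$, $\ell$ and $x\in U$, and estimate
\[
h(y)=\mu(x\lra y).
\]
The constants in this step depend only on $d$, $D_0$, $L$ and $\kappa$.

\smallskip
\textsc{Step 3.1.} We define the current. For $i\in U$, let $\sigma_i$ be the $(|U|-1)$-dimensional surface measure on the face $\cK\cap\{X_i=D(i)\}$, divided by $\Vol(\cK)$. For neighbours $i,j\in U$, let $\sigma_{ij}$ be the surface measure on the face $\cK\cap\{X_i-X_j=\ell_{ij}\}$, divided by $\sqrt2\,\Vol(\cK)$. Some of these measures may vanish. With $F=\sgn X_x$, put
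\[
s_i=\int F\,d\sigma_i,\qquad J_{ij}=\int F\,d\sigma_{ij}.
\]
We set these quantities to $0$ when an index is not in $U$. The symmetry $X\mapsto-X$ gives $J_{ji}=-J_{ij}$.

Let $i\in U\setminus\{x\}$, and project along the $i$th coordinate axis. The faces carrying $\sigma_i$ and the $\sigma_{ij}$, $j\sim i$, form the upper boundary of $\cK$ in this direction. They lie in distinct hyperplanes, so their projections cover that of $\cK$ with negligible overlaps. Thus $\sigma_i+\sum_j\sigma_{ij}$ projects to a multiple of the Lebesgue measure on the projection of $\cK$, which is a symmetric set. Since $F$ is odd and does not depend on $X_i$,
\begin{equation}\label{ward}
s_i+\sum_{j\sim i}J_{ij}=0\qquad\text{for all }i\ne x .
\end{equation}

The terms $s_i$ have a sign. Let $i\in U\setminus\{x\}$, and suppose that the total mass $\|\sigma_i\|$ is positive. As $\cK$ is stable under $\vee$ and $\wedge$, the Holley--Preston inequality shows that $\sigma_i/\|\sigma_i\|$ dominates $\mu(\,\cdot\mid X_i=t)$ for all $|t|<D(i)$. The function $F$ is increasing, and by Step~1,
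\[
\mu(F\mid X_i>0)=\mu(F\sgn X_i)=h(i).
\]
Consequently, whether or not $\sigma_i$ vanishes,
\begin{equation}\label{sink}
s_i\ge\|\sigma_i\|\,h(i)\ge0\qquad\text{for }i\in U\setminus\{x\} .
\end{equation}

\smallskip
\textsc{Step 3.2.} In this step and the next, $b$ is regular, $x\notin B_b^4$, and we write $B^r$ for $B^r_b$. We first bound the current:
\begin{equation}\label{Jbound}
|J_{ij}|\le C\,\mu(x\lra B^3)\le C\sum_{y\in B^3}h(y)\qquad\text{for neighbours }i,j\in B^1 .
\end{equation}

We need the following gluing property.
\begin{equation}\label{glue}
\begin{gathered}
\text{If $r\in\{1,4\}$ and $X,Y\in\cK$, some element of $\cK$}\\
\text{equals $Y$ on $B^r$ and $X$ outside $B^{r+1}$.}
\end{gathered}
\end{equation}
Indeed, for $i\in B^r$ and $j\notin B^{r+1}$, \eqref{screen} gives $|Y_i-X_j|\le D(i)+D(j)\le d_\ell(i,j)$. The prescribed values thus define a $1$-Lipschitz function $f$ on a subset of $\ZZ^d$. Extend it by $i\mapsto\inf_j\bigl(f(j)+d_\ell(i,j)\bigr)$, and truncate the result between $-D$ and $D$. This proves \eqref{glue}.

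To prove \eqref{Jbound} we may assume that $i,j\in U$. Condition on the values $\xi$ of $X$ outside $B^2$. For almost every $\xi$, the remaining coordinates are uniform on a convex body $\cK_\xi$ of dimension $k\le|B^2|$. Let $g_\xi$ be the density of $X_i-X_j$ on $\cK_\xi$. Since $F$ is a function of $\xi$, Fubini's theorem gives
\[
J_{ij}=\mu\bigl(F\,g_\xi(\ell_{ij})\bigr).
\]
By (R1) and \eqref{Dbounds}, the configurations $\pm\kappa\ind_{\{i\}}$ are in $\cK$. By \eqref{glue}, the range of $X_i-X_j$ on $\cK_\xi$ is then an interval of length $W\ge2\kappa$. The body $\cK_\xi$ contains the two cones over any section $\{X_i-X_j=t\}$ with apexes at points where $X_i-X_j$ is minimal and maximal. Comparing volumes, $g_\xi(t)W/k\le1$. So $g_\xi\le|B^2|/(2\kappa)$.

Finally, $g_\xi$ depends only on the values of $\xi$ in $B^3$. Given $(|X_u|)_u$, on the event that the cluster of $x$ misses $B^3$, the sign $F$ is symmetric and independent of these values. This event therefore contributes nothing to $J_{ij}$, and \eqref{Jbound} follows.

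\smallskip
\textsc{Step 3.3.} Conversely, we show that a connection to $B^3$ forces some absorption nearby:
\begin{equation}\label{hbound}
h(y)\le C\sum_{u\in B^4}s_u\qquad\text{for }y\in B^3 .
\end{equation}
We may assume that $y\in U$, since otherwise $h(y)=0$. Consider the event
\[
\mathcal H=\{X\in\cK:\ X_i\ge D(i)-\kappa\text{ for all }i\in B^4\}.
\]
Condition on the values $\xi$ outside $B^5$, and again write $\cK_\xi$ for the section. By \eqref{glue}, it contains a point $Y$ equal to $D$ on $B^4$. With $t=\kappa/(2D_1)$, the set $(1-t)Y+t\cK_\xi$ is contained in $\cK_\xi\cap\mathcal H$. Hence
\begin{equation}\label{high}
\mu(\mathcal H)\ge t^{|B^5|}.
\end{equation}

We now look for a site near $y$ whose face has substantial mass. Start from $u_0=y$. If $u_k$ has a neighbour $v\in U$ such that
\begin{equation}\label{descent}
D(v)+\ell_{u_kv}<D(u_k)+\kappa,
\end{equation}
let $u_{k+1}$ be such a neighbour. Stop when there is none, or when $|u_k-y|=L$. The path stays in $B^4$. By (R1), each step lowers $D$ by more than half the length of the edge used. So the procedure ends, and every subpath starting at a site $v$ has length less than $2D(v)$. By \eqref{subpath}, the path cannot reach distance $L$ from $y$. Its last site $u$ thus has all its neighbours in $B^4$, and
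\begin{equation}\label{end}
D(v)+\ell_{uv}\ge D(u)+\kappa\qquad\text{for all neighbours $v\in U$ of $u$.}
\end{equation}

For $X\in\mathcal H$, \eqref{end} gives $D(u)-X_v\le\ell_{uv}$ for these neighbours. So $X$ remains in $\cK$ when $X_u$ is raised to $D(u)$. In other words, $\mathcal H$ projects along the $u$th axis into the face carrying $\sigma_u$, whence
\[
\|\sigma_u\|\ge\mu(\mathcal H)/(2D_1).
\]
Moreover, on $\mathcal H$ we have $X_y>0$ and, by \eqref{descent} and \eqref{Dbounds},
\begin{align*}
X_{u_k}+X_{u_{k+1}}&\ge D(u_k)+D(u_{k+1})-2\kappa\\
&>\ell_{u_ku_{k+1}}+2D(u_{k+1})-3\kappa>\ell_{u_ku_{k+1}} .
\end{align*}
Thus $y\lra u$ on $\mathcal H$. The event $\{x\lra y,\ X_x>0\}$ has probability $h(y)/2$. It is increasing, because it says that $X_i+X_j>\ell_{ij}$ along some path from $x$ to $y$. The event $\mathcal H$ is increasing as well, and the intersection of the two is contained in $\{x\lra u,\ X_x>0\}$. By the FKG inequality, $h(u)\ge h(y)\mu(\mathcal H)$. Now \eqref{sink} yields
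\[
s_u\ge\frac{\mu(\mathcal H)^2}{2D_1}\,h(y).
\]
Together with \eqref{high} and the nonnegativity of the other terms, this proves \eqref{hbound}.

\smallskip
\textsc{Step 3.4.} Call an edge \emph{absorbing} if it lies in $B_b^1$ for some regular $b$ with $x\notin B_b^4$. Let $R=5dL+1$. By \eqref{Jbound} and \eqref{hbound}, every absorbing edge $ij$ satisfies
\begin{equation}\label{local}
|J_{ij}|\le C,\qquad |J_{ij}|+h(i)\le C\sum_{u\ne x:\ \dist(u,i)<R}s_u .
\end{equation}
Let $\rho(i)$ be the least number of absorbing edges on a lattice path from $x$ to $i$. Then $\rho(x)=0$. The function $\rho$ changes by at most $1$ along an absorbing edge, and does not change along any other edge. For $k\ge0$, put
\[
T_k=\sum_{u:\ \rho(u)>k}s_u .
\]
By \eqref{sink}, this sequence is nonnegative and nonincreasing. When we sum \eqref{ward} over $\{\rho>k\}$, the currents inside this set cancel. We are left with
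\[
T_k=\sum_{\substack{i\sim j\\ \rho(i)=k,\ \rho(j)=k+1}}J_{ij}.
\]
All edges in this sum are absorbing. The first bound in \eqref{local} gives $T_0\le C\,|\{\rho=0\}|$. In the second bound, each $u$ appears for a bounded number of edges and satisfies $|\rho(u)-k|<R$. So, for $k\ge R$ and some constant $C_1$,
\[
T_{k+R}\le T_k\le C_1\,(T_{k-R}-T_{k+R}),\qquad\text{whence}\qquad T_{k+R}\le\frac{C_1}{1+C_1}\,T_{k-R}.
\]
Therefore $T_k\le Ce^{-ck}T_0$.

Now let $k=\rho(y)\ge R$. On an open path from $x$ to $y$, the first site $i$ with $\rho(i)=k$ is an endpoint of an absorbing edge. Summing the bound on $h(i)$ in \eqref{local} over all such sites gives $h(y)\le CT_{k-R}$. We have proved that
\begin{equation}\label{quenched}
\mu(x\lra y)\le C\,|\{\rho=0\}|\,e^{-c\rho(y)}\qquad\text{whenever }\rho(y)\ge R .
\end{equation}
This also holds if $x\notin U$, since then no edge at $x$ is open.

\smallskip
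\textsc{Step 4.} It remains to average \eqref{quenched}. Let $r=|x-y|$, which we may assume large, and let $k=\lfloor r/L\rfloor$. Label each site $i$ by $b(i)=\lfloor i/L\rfloor$, coordinate by coordinate. All edges at $i$ lie in $B^1_{b(i)}$.

The labels along a lattice path from $x$ to a site $i$ with $|i-x|\ge r$ contain a self-avoiding path of $k$ vertices starting at $b(x)$. By Step~2.3, outside an event of $\QQ^*$-measure at most $e^{-k}$, every such path has at least $k/2$ regular labels. At most $9^d$ labels $b$ satisfy $x\in B^4_b$, and an edge involves at most two labels. Hence, outside that event,
\[
\rho(i)\ge k/4-9^d\qquad\text{for all $i$ with }|i-x|\ge r .
\]
For large $r$ this gives $\rho(y)\ge\max(R,k/5)$ and $|\{\rho=0\}|\le(2r)^d$. By \eqref{quenched},
\[
\bE\Bigl[\sup_\Lambda\PP^\omega_\Lambda(x\lra y)\Bigr]\le e^{-k}+Cr^de^{-ck}.
\]
This proves \eqref{conn}, and the theorem.
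\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
In the first case, take $\delta=K_0^{-d}$. No cell is poor when $K$ is a multiple of $K_0$, so \eqref{hypO} holds, and the bounds are \eqref{covrep} and \eqref{mass}. For the two walls, take $\omega\equiv1$ and let $\eta\to\infty$ at fixed $\Lambda$. The constants do not depend on $\eta\ge\eta_0$.

In the second case, \eqref{hypO} holds with $\delta=\bE[\omega_0]/2$, by the law of large numbers and the independence of the cells. By Theorem~\ref{thm}, almost surely,
\[
\sup_\Lambda\EE^\omega_\Lambda\bigl[|X_x|^p\bigr]+\sum_ye^{m'|x-y|}\sup_\Lambda\EE^\omega_\Lambda[X_xX_y]<\infty
\]
for all $x$ and all rational $m'<m$. The first term gives tightness. Since $p>2$, it also shows that means and covariances pass to the limit. The second term then gives the decay.
\end{proof}

\end{document}
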